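\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\simq}{\sim_{\mathbb{Q}}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dv}{div}

\title{On semi-ampleness for algebraic fiber spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

The pluricanonical direct images of an algebraic fiber space $f: X \to Y$ are
known to be positive in several numerical senses.
We show that their determinants define morphisms.
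Namely, if $f$ is weakly semistable and its general fiber has a good minimal
model, then
\[
\det f_*\omega_{X/Y}^{\otimes m} \quad \text{is semi-ample for every } m \ge 2.
\]
The fibers may have any Kodaira dimension, $m$ need not be large or divisible,
and log canonical boundaries are allowed.
This was known for fibers of Kodaira dimension zero, and for fibers of
general type when $m$ is large and divisible.

In \S1 we recall the models on which we work.
In \S2 we represent the determinant by a single divisor on a symmetric power
of $X$.
The assumption $m \ge 2$ enters in \S3: it forces a degenerate fiber of the
symmetric power to have only one minimal center outside this divisor.
We study the variation of such centers in \S4.
The main result (Theorem~\ref{main}) is proved in \S5 by means of a Hodge
theoretic criterion of Bakker, Filipazzi, Mauri and Tsimerman.
It yields canonical projective compactifications of the normalized moduli
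spaces of polarized manifolds with semi-ample canonical bundle (\S6).
An example in \S7 shows that the theorem is false for $m = 1$.

The ground field is $\mathbb{C}$.
We use the standard terminology of the minimal model program, and write snc
for simple normal crossing.
For a $\Q$-divisor $\Theta$, we denote by $\Theta^{=1}$ and $\Theta^{<1}$ its
parts with the indicated coefficients.
Pull-backs are sometimes omitted from the notation.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Locally stable model}

Abramovich and Karu \cite{AK} proved that, after a generically finite base
change, every algebraic fiber space is birational to a weakly semistable one,
that is, to a toroidal and equi-dimensional morphism with reduced fibers and
smooth base.
Kawamata \cite{Ka01} studied the topology and the Hodge theory of these models.
We need a larger class, due to Koll\'ar, which is closed under the minimal model
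program.

\begin{Defn}
A {\it family} $f: (X, \Delta) \to Y$ consists of a surjective morphism with
connected fibers from a normal projective variety to a smooth projective
variety, and an effective $\Q$-divisor $\Delta$ such that $K_X + \Delta$ is
$\Q$-Cartier.
If $m\Delta$ is integral, we put
\[
\lambda_m(f) = \det f_*\cO_X(m(K_{X/Y} + \Delta)).
\]

The family is {\it locally stable} if $(X, \Delta + f^*D)$ is lc over $U$ for
every reduced snc divisor $D$ on an open subset $U \subset Y$.
It is {\it good} if moreover $K_X + \Delta$ is $f$-semi-ample, and
{\it stable} if $K_X + \Delta$ is even $f$-ample.

The {\it canonical model} of a good family is the factorization of $f$ into
a contraction $h: X \to Z$ and a morphism $\pi: Z \to Y$ such that
$K_{X/Y} + \Delta \simq h^*H$ for a $\pi$-ample $\Q$-Cartier divisor $H$.
\end{Defn}

We shall use the following known facts.

(F1) A family is locally stable if and only if $f$ is flat and all the fibers
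$(X_y, \Delta_y)$ are semi-log canonical.
In order that this holds near $y$, it is enough that $(X, \Delta + f^*D)$ is lc
for one snc divisor $D$ having $y$ as a zero-dimensional stratum.
The connectedness of the fibers is not needed here
(\cite{Ko23}~4.54 and 4.55).
Thus a weakly semistable morphism with $\Delta = 0$ is locally stable.
Local stability is preserved by fiber products, and by any base change
$Y' \to Y$ from a smooth projective variety whose image meets the locus of normal
fibers.

(F2) If $f$ is locally stable and its geometric generic fiber has a good minimal
model, then a dlt model of $(X, \Delta)$ has a good minimal model over $Y$.
Indeed, all the lc centers dominate $Y$, so that \cite{HMX}~Theorem~1.2 and
\cite{HX}~Theorem~1.1 apply.
The result is a good family (\cite{Ko23}~4.57) with the same $\lambda_m$.

(F3) For a good family, $K_{X/Y} + \Delta$, hence $H$, is nef.
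This is \cite{Fu18}~Theorem~1.11, applied after base change to curves.

\begin{Lem}\label{compare}
Let $f_i: (X_i, \Delta_i) \to Y$ $(i = 1, 2)$ be families related by a birational
map over $Y$ which is crepant on the generic fibers, and let
$p_i: \tilde X \to X_i$ be a common resolution.
Assume that $f_1$ is flat with reduced fibers and that $f_2$ is good.
Then
\[
E = p_1^*(K_{X_1} + \Delta_1) - p_2^*(K_{X_2} + \Delta_2)
\]
is effective.
In particular, $E = 0$ if both families are good.
The same holds for families given over an open subset of $Y$.
\end{Lem}

\begin{proof}
The divisor $E$ is vertical and $-E$ is $p_1$-nef.
By the negativity lemma it is enough to show that $p_{1*}E \ge 0$.
A vertical prime divisor on $X_1$ dominates a prime divisor $P$ on $Y$.
Its coefficient in $E$ is its log discrepancy for $(X_2, \Delta_2 + f_2^*P)$,
which is non-negative, minus its log discrepancy for $(X_1, \Delta_1 + f_1^*P)$,
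which is non-positive.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Determinant section}

The determinant of a direct image gives a section on a fiber power.
This is the fiber product trick of Viehweg \cite{Vi83}; the same section
defines the canonical point processes of Berman \cite{Be}.
The property that we exploit is that it is the only alternating section.

\begin{Defn}\label{rigid}
Let $g: (W, B) \to Y$ be a good family and $M$ a $\Q$-divisor on $Y$.
An effective $\Q$-divisor $A$ on $W$ is called a {\it rigid divisor} with
{\it base part} $M$ if the following conditions are satisfied:

(a) $K_{W/Y} + B \simq A + g^*M$.

(b) $\Supp A$ does not contain $g^{-1}(P)$ for any prime divisor $P$ on $Y$.

(c) There is a rational number $c > 1$ such that
$h^0(W_y, \cO(\lceil cA_y \rceil)) = 1$ for general $y \in Y$.
\end{Defn}

\begin{Prop}\label{determinant}
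Let $f: (X, \Delta) \to Y$ be a good family, and let $m \ge 2$ be an integer
such that $m\Delta$ is integral and $f_*\cO_X(m(K_{X/Y} + \Delta))$ has rank
$r > 0$.
Then there is a good family over $Y$ carrying a rigid divisor with base part
$\frac 1m \lambda_m(f)$.
\end{Prop}

\begin{proof}
Multiplying $X$ by a fixed abelian surface does not change $\lambda_m$, so we may
assume that the fibers have dimension at least $2$.
Let $f^r: (X^r, \Delta^r) \to Y$ be the $r$-fold fiber product, where
$\Delta^r = \sum \pr_i^*\Delta$.
It is a good family.
The symmetric group acts on $X^r$ freely in codimension one.
Let $q: X^r \to W$ be the quotient, and define $B$ by $q^*B = \Delta^r$.
Since $q$ is \'etale in codimension one, $g: (W, B) \to Y$ is also good.

Put $L = m(K_{X/Y} + \Delta)$ and $L^r = \sum \pr_i^*L$.
The smooth locus of $f^r$ is dense in every fiber, its complement has
codimension at least two, and $L^r$ is Cartier on it.
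Outside a subset of codimension two in $Y$, the sheaf $f_*\cO_X(L)$ has local
bases $s_1, \dots, s_r$.
The determinants $\det(\pr_i^*s_j)$ glue and extend to the
{\it determinant section}
\[
s \in H^0(X^r, \cO(L^r) \otimes f^{r*}\lambda_m(f)^{-1}).
\]
Its divisor is symmetric, so it is equal to $q^*(mA)$ for an integral divisor
$mA$.
This gives (a).

Let $P$ be a prime divisor on $Y$.
As $f^*P$ is reduced, a section of $L$ which vanishes on all its components is
divisible by the local equation of $P$.
Therefore the $s_j$ remain linearly independent on the smooth locus of the fiber
over the generic point of $P$, and $s$ does not vanish identically on the power
of this fiber.
This gives (b).

A section of $mA_y$ is a symmetric rational function $\phi$ on $X_y^r$ such that
$\phi s$ belongs to $H^0(X_y, L_y)^{\otimes r}$.
This tensor is alternating, hence $\phi$ is constant.
Thus (c) holds with $c = m$.
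\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Minimal center}

In this section, $g: (W, B) \to Y$ is a good family and $A$ is a rigid divisor
with base part $M$.
Let $h: W \to Z$, $\pi: Z \to Y$ and $H$ be its canonical model.
By (a), we have $A = h^*A_Z$ for an effective $\Q$-Cartier divisor
$A_Z \simq H - \pi^*M$.
We fix a reduced snc divisor $D$ on $Y$.

\begin{Defn}
A {\it center} is either $Z$ or the image in $Z$ of an lc center of
$(W, B + g^*D)$.
It is {\it essential} if it is not contained in $\Supp A_Z$.
\end{Defn}

Let $\rho: W' \to W$ be a log resolution of $(W, B + g^*D + A)$, and put
$g' = g\rho$ and $h' = h\rho$.
We define $\Theta$ and $N$ by
\begin{equation}\label{Theta}
K_{W'} + \Theta = \rho^*(K_W + B + g^*D - cA), \qquad
N = \lceil -\Theta^{<1} \rceil.
\end{equation}
The coefficients of $\Theta$ are at most $1$, and the essential centers are
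exactly the images of the strata of $(W', \Theta^{=1})$, including $W'$ itself.
We have $N \ge 0$ and $\rho_*N \le \lceil cA \rceil$.
Hence a local section of $g'_*\cO_{W'}(N)$ is a rational function on $Y$ by (c),
and it has no poles by (b).
Thus
\begin{equation}\label{rank one}
g'_*\cO_{W'}(N) = \cO_Y.
\end{equation}
On the other hand,
\begin{equation}\label{Fano}
K_{W'} + \Theta \simq g'^*(K_Y + D + cM) - (c-1)h'^*H.
\end{equation}
The last term allows us to lift sections, as in the adjunction theorem for
quasi-log varieties of Ambro \cite{Am03}.

\begin{Lem}\label{lift}
Let $C \ne Z$ be a union of essential centers.
Choose $\rho$ so that $h'^{-1}(C)$ is a divisor having snc with the other
divisors, and let $S$ be the sum of the components of $\Theta^{=1}$ which are
mapped into $C$.
Then every stratum of $\Theta^{=1}$ which is mapped into $C$ is contained in $S$,
and $\cO_Y \to g'_*\cO_S(N)$ is surjective.
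\end{Lem}

\begin{proof}
A stratum mapped into $C$ lies in a component of $h'^{-1}(C)$.
By the snc condition, this component is one of those which define the stratum,
so it belongs to $S$.
In particular, no stratum of $(W', \Theta^{=1} - S)$ is mapped into $C$.

By (\ref{Fano}), the divisor
\[
N - S - (K_{W'} + \{\Theta\} + \Theta^{=1} - S) = -(K_{W'} + \Theta)
\]
is $\Q$-linearly equivalent to the pull-back of a $\pi$-ample divisor.
In this situation the theorem of Ambro and Fujino (\cite{Fu11}~Theorem~6.3)
says that the associated points of $R^1h'_*\cO_{W'}(N - S)$ are generic points of
images of strata of $(W', \Theta^{=1} - S)$, and that
$R^1\pi_*(h'_*\cO_{W'}(N - S)) = 0$.
The sheaf $h'_*\cO_S(N)$ is supported on $C$, so the first assertion shows that
$h'_*\cO_{W'}(N) \to h'_*\cO_S(N)$ is surjective.
By the second, it remains surjective after applying $\pi_*$.
We conclude by (\ref{rank one}).
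\end{proof}

\begin{Cor}\label{unique}
Let $y$ be a point of $Y$, not necessarily closed.
Among the essential centers whose images contain $y$, there is one which is
contained in all the others.
\end{Cor}

We call it the {\it minimal center} at $y$.

\begin{proof}
Suppose that there are two minimal ones $C_1 \ne C_2$, and apply
Lemma~\ref{lift} to $C_1 \cup C_2$.
Over a neighborhood of $y$, every stratum of $S$ is mapped onto $C_1$ or onto
$C_2$.
Hence a component of $S$ mapped onto $C_1$ cannot meet a component mapped onto
$C_2$ there.
The stalk of $g'_*\cO_S(N)$ at $y$ is then a direct sum of two non-zero modules,
and cannot be a quotient of the local ring $\cO_{Y,y}$.
\end{proof}

By (b), each component $D_i$ of $D$ is the image of an essential center.
Therefore the minimal center at a point $y \in D_i$ is mapped into $D_i$.

\begin{Cor}\label{base change}
(1) $\Supp A$ contains no fiber of $g$.
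Consequently, if $\nu: Y' \to Y$ is a morphism from a smooth projective variety
whose image contains a general point of $Y$, then the pull-back of $A$ is a rigid
divisor with base part $\nu^*M$.

(2) Let $f$, $m$ and $r$ be as in Proposition~\ref{determinant}.
Let $f'$ be the base change of $f$ by a morphism $\nu: Y' \to Y$ from a smooth
projective variety.
If the general fiber of $f'$ is normal and satisfies $h^0(m(K + \Delta)) = r$,
then $\lambda_m(f') \cong \nu^*\lambda_m(f)$.
\end{Cor}

\begin{proof}
(1) Choose $D$ having a given point $y$ as a zero-dimensional stratum.
The minimal center at $y$ is mapped to $y$, and is not contained in $\Supp A_Z$.

(2) The pull-back of the determinant section of $f$ is alternating.
So it is the product of the determinant section of $f'$ and a rational section of
$\lambda_m(f') \otimes \nu^*\lambda_m(f)^{-1}$.
The latter has neither zeros nor poles by (1).
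\end{proof}

Next we bound $M$ from below in terms of the minimal center.
The perturbation in the proof is modeled on the argument by which Viehweg
\cite{Vi83} passes from one pluricanonical direct image to all those with
$m \ge 2$.

\begin{Prop}\label{inequality}
Let $\dim Y \ge 2$, and let $D = T$ be a smooth prime divisor.
Let $C$ be the minimal center at the generic point of $T$, put
$d = \dim C - \dim T$, and consider the $\Q$-divisor class
$\Lambda = \pi_*(H^{d+1} \cdot C)$ on $T$.
Then there is a constant $a > 0$ such that
\[
M \cdot R \ge a\, \Lambda \cdot R
\]
for every curve $R$ cut out on $T$ by general members of any very ample linear
systems on $Y$.
Here $R = T$ if $T$ is a curve.
\end{Prop}

\begin{proof}
We take $W'$ and $S$ as in Lemma~\ref{lift}.
Every lc center of $(W, B + g^*T)$ is mapped onto $T$ or onto $Y$, for otherwise
we could locally add to $T$ a smooth divisor through its image and contradict the
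local stability.
Hence every stratum $\Sigma$ of $\Theta^{=1}$ contained in $S$ is mapped onto
$T$, and therefore onto $C$.

We first fix the constants.
Let $\Theta_1$ be obtained by putting $c = 1$ in (\ref{Theta}).
Then $\Theta \le \Theta_1$ and $\Theta^{=1} = \Theta_1^{=1}$, and the
coefficients of $\Theta_1^{<1}$ are at most $1 - \eta$ for some $0 < \eta \le 1$.
For $t$ in a dense open subset of $T$, our divisors cut out an snc configuration
on the fiber $S_t$, and the degrees of $H$ on the $\Sigma_t$ with respect to a
fixed very ample divisor are bounded by a number $\mu$.
So an effective $\Q$-divisor on $\Sigma_t$ which is numerically equivalent to $H$
has multiplicity at most $\mu$ at every point.
We choose a rational number $\epsilon > 0$ such that $\epsilon\mu < \eta$ and
$1 + \epsilon \le c$.
Since (c) persists when $c$ is decreased, we may assume that $c = 1 + \epsilon$.
Let $v > 0$ be the degree of $H^d$ on a general fiber of $C \to T$.
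We claim that $a = \epsilon/(c(d+1)v)$ has the required property.

We write $R = T \cap Y_1$ for a general complete intersection surface $Y_1$.
By the Bertini theorem, $W$, $Z$, $W'$, $\Theta$, $N$ and $S$ restrict to the
corresponding objects for the family over $Y_1$, and $C$ and the $\Sigma$ remain
irreducible.
Thus we may assume that $Y$ is a surface and $T = R$, with the same constants.
Put $\Theta_S = (\Theta - S)|_S$.
By (\ref{Fano}) and Lemma~\ref{lift},
\[
K_{S/R} + \Theta_S \simq cg'^*M - \epsilon h'^*H, \qquad
g'_*\cO_S(N) = \cO_R.
\]
For every $q \in R$, some component of the fiber over $q$ has coefficient at
least $1$ in $\Theta_S + g'^*q$.
Indeed, otherwise $N|_S \ge g'^*q$, which contradicts the second formula.

Let $\tau$ be a rational number smaller than $\Lambda \cdot R/((d+1)v)$, and
let $q_0 \in R$ be a point.
Since $H$ is nef and $\pi$-ample, $H - \tau\pi^*q_0$ is big on $C$ by the
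inequality of Siu.
We take an effective $\Q$-Cartier divisor on $C$ which is $\Q$-linearly
equivalent to it, and let $A'$ be its pull-back to $S$.
Then $A'$ contains no stratum $\Sigma$, and
\[
K_{S/R} + \Theta_S + \epsilon A' \simq g'^*(cM - \epsilon\tau q_0).
\]
For general $t$, the multiplicities of $\epsilon A'$ on each $\Sigma_t$ are less
than $\eta$.
By the inversion of adjunction from the smallest stratum through a given point,
applied to the positive part of $\Theta_S$, the pair
$(S, \Theta_S + \epsilon A')$ is sub-slc over the generic point of $R$.

We blow up $W'$ along smooth centers over $\Supp A'$, having normal crossings
with the given divisors, until the crepant transform $(\tilde S, \tilde\Theta)$
of this pair is an snc pair.
The strata of $\tilde S$ are the strict transforms of those of $S$, so they
dominate $R$.
The morphism $\tilde S \to S$ is an isomorphism over the points of codimension
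one.
Thus the sections of the effective divisor $\lceil -\tilde\Theta^{<1} \rceil$ on
the generic fiber are sections of $N$, and form a space of dimension one.
In other words, $(\tilde S, \tilde\Theta) \to R$ is a basic slc-trivial
fibration.
Its moduli part is nef by \cite{Fu22}~Theorem~1.2.
This means that
\[
c\, M \cdot R - \epsilon\tau \ge \sum_{q \in R} (1 - b_q),
\]
where $b_q$ is the lc threshold of the fiber over $q$.
We have seen that $b_q \le 1$.
We obtain the claim by letting $\tau$ tend to its upper bound.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{CM divisor}

In this section, $g: (V, \Delta) \to T$ is an arbitrary good family.
Let $h: V \to C$, $\pi: C \to T$ and $H$ be its canonical model, and put
$d = \dim C - \dim T$.

\begin{Defn}
The {\it CM divisor} of $g$ is the $\Q$-linear equivalence class
$\Lambda = \pi_*(H^{d+1})$ on $T$.
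\end{Defn}

We combine two known results.
For related positivity theorems when the fibers have Kodaira dimension one, see
Hattori \cite{Ha}.

(F4) A stable family over a dense open subset of $T$ extends to a stable family
after a generically finite base change $T_1 \to T$ from a smooth projective
variety.
The scheme of isomorphisms between two stable families is finite and unramified
over the base (\cite{Ko23}, Chapter~8).
The CM divisor of a stable family is the pull-back of an ample class on the
moduli space (Patakfalvi and Xu \cite{PX}).

(F5) On a resolution $\tilde C$ of $C$, the canonical bundle formula writes the
pull-back of $H + \pi^*K_T$ as $K_{\tilde C} + \tilde B + \tilde J$.
The coefficient of a prime divisor in the {\it discriminant} $\tilde B$ is one
minus the lc threshold of its pull-back over its generic point.
If $\tilde C$ is sufficiently high, then the {\it moduli part} $\tilde J$ is
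semi-ample (\cite{BFMT}~Theorem~1.5).

\begin{Prop}\label{CM}
The CM divisor of a good family is semi-ample.
\end{Prop}

\begin{proof}
We fix $t \in T$ and an snc divisor $D$ having $t$ as a zero-dimensional stratum.
We may assume that $\tilde B + \pi^*D$ has snc support.
Its coefficients are at most $1$, because it is the discriminant of the lc pair
$(V, \Delta + g^*D)$.
Let $\tilde\Gamma \simq \tilde J$ be a general effective $\Q$-divisor with small
coefficients, and let $\Delta_C = B_C + \Gamma$ be the image of
$\tilde B + \tilde\Gamma$ on $C$.
Then $B_C$ is effective, $K_{C/T} + \Delta_C \simq H$, and
$(C, \Delta_C + \pi^*D)$ is lc.
By (F1), $(C, \Delta_C) \to T$ is stable over a neighborhood $U$ of $t$.
As $t$ is arbitrary, $\pi$ is flat with reduced fibers.

Let $\nu: T_1 \to T$ and $(C_2, \Delta_2) \to T_1$ be a stable extension as in
(F4), and let $(C_1, \Delta_1) \to T_1$ be the base change of $(C, \Delta_C)$.
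Let $H_i$ be the pull-back of $K_{C_i/T_1} + \Delta_i$ to a common resolution.
By Lemma~\ref{compare}, $E = H_1 - H_2$ is effective and vanishes over
$\nu^{-1}(U)$.
If $\Lambda_2$ is the CM divisor of $C_2$, then
\begin{equation}\label{difference}
\nu^*\Lambda \simq \Lambda_2 + G, \qquad
G = \pi_*\Bigl(E \cdot \sum_{i=0}^d H_1^i \cdot H_2^{d-i}\Bigr).
\end{equation}
Since the $H_i$ are nef over $T_1$, the divisor $G$ is effective, and it is
disjoint from $\nu^{-1}(U)$.
The class $\Lambda_2$ is semi-ample and numerically trivial on $\nu^{-1}(t)$.
Hence $\nu^*\Lambda$ is represented by an effective $\Q$-divisor disjoint from
$\nu^{-1}(t)$.
Its image on $T$ represents a positive multiple of $\Lambda$ and does not
contain $t$.
\end{proof}

The next statement is a version for lc pairs of the isotriviality theorem of
Kawamata \cite{Ka85}.
It will be important that the covering is \'etale.

\begin{Prop}\label{isotrivial}
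Assume that $T$ is a curve, that $\deg \Lambda = 0$, and that $(V, \Delta)$ is klt
over the generic point of $C$.
Then, after a finite \'etale base change, $(V, \Delta)$ is crepant birational
over $T$ to a product $(V_0, \Delta_0) \times T$, where $\Delta_0$ is a
$\Q$-divisor which we do not require to be effective.
\end{Prop}

\begin{proof}
{\it Step 1.}
We use the notation of the preceding proof.
By (\ref{difference}), we have $\deg \Lambda_2 = 0$ and $E \cdot H_2^d = 0$.
So $E$ is exceptional over $C_2$.
It is also nef over $C_2$, hence $E = 0$ by the negativity lemma, and
$(C_1, \Delta_1) \cong (C_2, \Delta_2)$.
Thus $(C, \Delta_C) \to T$ is a stable family whose fibers are all isomorphic.
By (F4), we may assume after a finite \'etale base change that it is a product
$(C_0, \Delta_{C_0}) \times T$.
Then $H$ and $B_C$ are pulled back from $C_0$.

{\it Step 2.}
Let $K = \mathbb{C}(C_0)$, and let $(V_K, \Delta_K) \to T_K$ be the generic
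fiber over $C_0$.
Its relative log canonical divisor is $\Q$-linearly trivial.
Over $\bar K$, its discriminant is effective and its moduli part is nef, so both
have degree zero.
The first fact says that $V_{\bar K} \to T_{\bar K}$ is a good family.
The second implies that its geometric generic fiber is obtained by extension of
scalars from a klt pair $(F, \Delta_F)$ over $\bar K$
(\cite{Am05}~Theorem~3.3).

The group $\Aut^0(F, \Delta_F)$ is an abelian variety of dimension
$h^1(F, \cO_F)$ (\cite{Am05}, \cite{Xu}).
The automorphisms of the pair which preserve an ample line bundle form a linear
algebraic group, which is therefore finite.
It follows that $\Aut^0(F, \Delta_F)$ acts transitively on each coset of
$\Pic^0(F)$ which consists of ample bundles.
We fix an ample line bundle $L$ on $V$.
By what we have just seen, the polarized family $(V_K, \Delta_K, L)$ is \'etale
locally trivial over a dense open subset of $T_K$.

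We choose a general point $t_0 \in T(\mathbb{C})$, and now let $(F, \Delta_F)$
denote the fiber of $V_K$ over $t_0$, which is defined over $K$.
The polarized isomorphisms from $F$ to the fibers form a torsor under a finite
group scheme over a neighborhood of $t_0$.
Let $I$ be the smooth completion of its component through the identity of $F$.
Having a rational point, $I$ is geometrically connected.
The covering $I_{\bar K} \to T_{\bar K}$ is Galois, its group acts faithfully on
$F_{\bar K}$, and the generic fibers of $V_K \times_{T_K} I$ and $F \times I$ over
$I$ are equivariantly isomorphic.

{\it Step 3.}
We claim that $I \to T_K$ is \'etale.
We work over $\bar K$ and fix $q \in I$.
The two good families over $I$ are crepant birational by Lemma~\ref{compare}.
Hence any component of the fiber of $V_K \times_{T_K} I$ over $q$ is an lc place
of the plt pair $(F \times I, \Delta_F \times I + F \times q)$, and coincides with
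$F \times q$ as a valuation.
The inertia group of $q$ acts trivially on this fiber and faithfully on
$F \times q$.
So it is trivial, and the claim follows.

Therefore $I_{\bar K} \cong T'_{\bar K}$ for a finite \'etale covering $T' \to T$
defined over $\mathbb{C}$.
This isomorphism takes the rational point of $I$ to a point over $t_0$, which is
defined over $\mathbb{C}$.
An isomorphism of connected coverings is determined by the image of one point.
Hence it is invariant under $\mathrm{Gal}(\bar K/K)$, and $I \cong T'_K$.

{\it Step 4.}
We replace $T$ by $T'$, and let $(V_0, \Delta_0)$ be the fiber of $g$ over $t_0$.
We have obtained a birational map from $(V, \Delta)$ to
$(V_0, \Delta_0) \times T$ which is an isomorphism of pairs over the generic point
of $C$.
The two log canonical divisors are $\Q$-linearly equivalent on a common
resolution.
So their difference is the pull-back of a $\Q$-principal divisor on $C$, which is
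equal to the difference of the two discriminants.
Both discriminants are pulled back from $C_0$.
Thus we can make the map crepant by adding to $\Delta_0$ the pull-back of a
$\Q$-Cartier divisor on $C_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Semi-ampleness theorem}

We come to the main result.

\begin{Thm}\label{main}
Let $f: (X, \Delta) \to Y$ be a locally stable family, for example a weakly
semistable algebraic fiber space with $\Delta = 0$.
Assume that its geometric generic fiber has a good minimal model.
Then
\[
\lambda_m(f) = \det f_*\cO_X(m(K_{X/Y} + \Delta))
\]
is semi-ample for every integer $m \ge 2$ such that $m\Delta$ is integral.
\end{Thm}

In the weakly semistable case, $\lambda_m(f)$ was known to be nef (Viehweg
\cite{Vi10}, Fujino \cite{Fu16}).
It was also known to be big when the direct image is non-zero and the variation is
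maximal (Kawamata \cite{Ka85}, Koll\'ar \cite{Ko87}, Viehweg \cite{Vi83}).
The two cases in which the semi-ampleness was known are contained in (F4) and
(F5), and both are used in our proof.
According to the recent preprints on the abundance conjecture \cite{OAI},
\cite{HJL}, the hypothesis on the good minimal model holds whenever the direct
image is non-zero.
We do not use these preprints.

By (F2) and Proposition~\ref{determinant}, Theorem~\ref{main} is a consequence of
the following:

\begin{Thm}\label{main rigid}
The base part $M$ of a rigid divisor is semi-ample.
\end{Thm}

A variation of Hodge structure is of {\it Calabi--Yau type} if the deepest
non-zero piece of its Hodge filtration has rank one.
The canonical extension of this piece is its {\it Hodge bundle}.

\begin{Thm}[Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT}]\label{criterion}
Let $Y$ be a smooth projective variety.
Let $M$ be the Hodge bundle of a polarizable integral pure variation of
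Calabi--Yau type on the complement of an snc divisor, with unipotent local
monodromies.
Then $M$ is semi-ample if the following conditions are satisfied:

(1) For every subvariety $T \subset Y$ on which $M$ is not big, there is a curve
$R \subset T$ through a general point of $T$ such that $M \cdot R = 0$.

(2) If the pull-back of $M$ to a projective nodal curve is numerically trivial,
then it is torsion.
\end{Thm}

This is Theorem~1.6 of \cite{BFMT}, where (2) is called torsion combinatorial
monodromy, and where (1) is replaced by integrability.
The latter asks, for $T$ as in (1), that the transcendental part of the limit
variation on $T$ should not have a generically finite period map.
Here the transcendental part is the smallest rational subvariation of a weight
graded piece which contains $M$.
Let us check that (1) implies this.
On a curve $R$ as in (1) through a very general point, the curvature of $M$
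vanishes, so $M$ is a local subsystem of rank one.
It has finite monodromy by \cite{De}~4.2.8.
After a finite covering it lies in the fixed part, which is a constant rational
subvariation.
The fixed part contains the transcendental part at the very general point, and so
the period map is constant on $R$.

In the rest of this section we use the notation of \S3.

\begin{Lem}\label{Hodge}
After a generically finite base change, $M$ is $\Q$-linearly equivalent to the
Hodge bundle of a variation as in Theorem~\ref{criterion}.
In particular, $M$ is nef.
\end{Lem}

\begin{proof}
The morphism $g: (W, B - A) \to Y$ is an lc-trivial fibration; the rank condition
in the definition follows from (c).
By the local stability and Corollary~\ref{base change}, its discriminant is zero
on $Y$ and after every generically finite base change.
So its moduli part is always the pull-back of $M$.

We recall the Hodge theoretic description of the moduli part
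(\cite{Am04}~\S5 in the klt case, \cite{Ko07}~\S8.4 and \cite{FG} in general).
One takes the cyclic covering which trivializes $K + B - A$ on a log resolution
of the general fiber, and removes the part of the boundary with coefficient one.
After a generically finite base change, the middle cohomology is an admissible
graded polarizable variation of integral mixed Hodge structure with unipotent
local monodromies, on which a finite cyclic group acts.
For one character $\chi$, the deepest Hodge piece of the $\chi$-eigenspace has
rank one, and its canonical extension is the moduli part up to $\Q$-linear
equivalence.

We take the weight graded piece containing this line, and in it the rational
subvariation given by the Galois conjugates of $\chi$.
If $\chi$ is real, this is of Calabi--Yau type.
Otherwise we shift the Hodge types by $(e, -e)$ on the $\chi$-eigenspace and by
$(-e, e)$ on the $\bar\chi$-eigenspace, where $e$ is a large even integer.
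The local system and the polarization are unchanged, and our line becomes the
deepest piece.
\end{proof}

Theorem~\ref{main rigid} is now reduced to Propositions~\ref{main1} and
\ref{main2}, which verify the two conditions for every rigid divisor.
As in \cite{FG}, \cite{FL} and \cite{BFMT}, we restrict the family to minimal lc
centers.
In our case their fibers need not be of Calabi--Yau type.

We use the sources of Koll\'ar \cite{Ko11}.
Let $(W^d, B^d)$ be a $\Q$-factorial dlt model of $(W, B + g^*D)$.
A {\it source} of a center $C \ne Z$ is an lc center $V$ of $(W^d, B^d)$ which is
minimal among those mapped onto $C$.
The adjunction gives a dlt pair $(V, \Delta_V)$.
Its lc centers are those of $(W^d, B^d)$ which are properly contained in $V$, so
it is klt over the generic point of $C$.
We need two facts (\cite{Ko11}~Theorem~10 and Proposition~14):

(S1) An lc center of $(W^d, B^d)$ whose image contains $C$ contains a source
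of $C$.

(S2) Any two sources of $C$ are related by a birational map over $Z$ which
commutes with the Poincar\'e residue maps of $k(K_{W^d} + B^d)$, for $k$ even and
sufficiently divisible.

\begin{Lem}\label{source}
Let $T$, $C$ and $\Lambda$ be as in Proposition~\ref{inequality}, let $V$ be a
source of $C$, and let $V \to T' \to T$ be the Stein factorization.
Then $T' \to T$ is \'etale and $(V, \Delta_V) \to T'$ is a good family.
Its canonical model $C'$ is finite over $C$, and the image on $T$ of its CM divisor
$\Lambda'$ is a positive multiple of $\Lambda$.
\end{Lem}

\begin{proof}
An snc divisor on $T$ is locally the restriction of a divisor $D'$ on $Y$ such
that $T + D'$ is snc.
Then $(W^d, B^d + g^*D')$ is lc, and so is $(V, \Delta_V + g^*D')$ by the
adjunction.
By (F1), $V \to T$ is flat with reduced fibers, hence $T' \to T$ is \'etale.
The other assertions follow from $K_{V/T} + \Delta_V \simq h^*H|_V$.
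\end{proof}

\begin{Prop}\label{main1}
$M$ satisfies the condition (1) of Theorem~\ref{criterion}.
\end{Prop}

\begin{proof}
Let $T_0 \subset Y$ be a subvariety of positive dimension.
On a smooth birational model of $Y \times \mathbb{P}^1$, there is a smooth prime
divisor which is mapped onto $T_0 \times \{0\}$.
We cut this model by general hyperplanes until the divisor is generically finite
over $T_0$.
By Corollary~\ref{base change}, it is thus enough to treat a smooth prime divisor
$T \subset Y$ of dimension $e \ge 1$.
We use the notation of Lemma~\ref{source}.
By Proposition~\ref{CM}, $\Lambda'$ is semi-ample.

Assume first that $\Lambda'$ is big.
Then $\Lambda - bL|_T$ is effective for an ample divisor $L$ on $Y$ and some
$b > 0$.
For a rational number $\delta > 0$, the divisor $M + \delta L$ is ample.
Proposition~\ref{inequality} gives
\[
M \cdot (M + \delta L)^{e-1} \cdot T \ge ab\, L \cdot (M + \delta L)^{e-1} \cdot T.
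\]
If the numerical dimension $n$ of $M|_T$ were less than $e$, the left hand side
would be $O(\delta^{e-n})$, while the right hand side would be at least a positive
multiple of $\delta^{e-n-1}$.
Hence $M|_T$ is big.

Assume next that $\Lambda'$ is not big.
Then there is a curve $R$ through a general point of $T'$ such that
$\Lambda' \cdot R = 0$.
Since $C' \to T'$ is flat with irreducible general fiber, the inverse image $C'_R$
of $R$ is irreducible and not contained in the pull-back of $A_Z$.
Let $v' > 0$ be the degree of $H^d$ on a fiber.
As $H$ is nef,
\[
0 = H^{d+1} \cdot C'_R = H^d \cdot A_Z \cdot C'_R + v'\, M \cdot R
\ge v'\, M \cdot R.
\]
Therefore $M \cdot R = 0$.
\end{proof}

We say that a non-zero rational $k$-canonical form on a projective variety is
{\it klt} if its order along every divisor over the variety is greater than $-k$.

\begin{Lem}\label{root}
Let $\omega$ be a klt form on a projective variety $F$.
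If $\tau^*\omega = \mu\omega$ for a birational self-map $\tau$ of $F$ and a
constant $\mu$, then $\mu$ is a root of unity.
\end{Lem}

\begin{proof}
We adjoin a $k$-th root of $\omega$ to the function field of $F$.
This root is a holomorphic form of top degree on a smooth projective model of the
extension.
The map $\tau$ lifts to the extension and multiplies the form by a $k$-th root of
$\mu$.
The assertion follows from the finiteness of the canonical representation
(\cite{Ue}~Theorem~14.10).
\end{proof}

\begin{Prop}\label{main2}
$M$ satisfies the condition (2) of Theorem~\ref{criterion}.
\end{Prop}

\begin{proof}
{\it Step 1.}
We may assume that the nodal curve is connected and that its image $\Gamma$ is a
curve.
Replacing $Y$ by $Y \times \mathbb{P}^1$ if necessary, we may assume that
$\dim Y \ge 2$.
A general complete intersection surface of large degrees containing $\Gamma$ is
normal.
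We take a resolution of it on which the inverse image $D$ of $\Gamma$ is an snc
curve.
Since $D \to \Gamma$ has connected fibers, a nowhere vanishing section of a
multiple of $M|_D$ descends to a continuous section on $\Gamma$, and the pull-back
of the latter to a nodal curve is regular.
By Corollary~\ref{base change}, we are reduced to the following assertion: if $Y$
is a surface and $D = \sum D_i$ is a connected snc curve such that
$M \cdot D_i = 0$ for all $i$, then $M|_D$ is torsion.

{\it Step 2.}
Let $C_i$ and $C_p$ be the minimal centers at the generic point of $D_i$ and at a
node $p$ of $D$.
The center $C_p$ is mapped to $p$, and $C_p \subset C_i$ if $p \in D_i$, by
Corollary~\ref{unique}.
We fix an even and sufficiently divisible integer $k$ and a section $s$ of
\[
k(K_{W^d} + B^d) - kg^*(K_Y + D + M)
\]
with divisor $kA$.
It is pulled back from $Z$.

Let $V_p$ be a source of $C_p$.
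The residue trivializes the fiber of $\cO(k(K_Y + D))$ at $p$.
So, for a non-zero vector $u$ in the fiber of $\cO(kM)$ at $p$, the residue of $s$
gives a rational $k$-canonical form $\omega(u)$ on $V_p$.
It is linear in $u$, and its divisor is $k(A - \Delta_{V_p})$.
Every lc center of $(V_p, \Delta_{V_p})$ lies in $\Supp A$, by the minimality of
$C_p$ and of $V_p$.
Thus $\omega(u)$ is klt.
By (S2), the birational class $[u]$ of the pair $(V_p, \omega(u))$ does not
depend on the source.
By Lemma~\ref{root},
\begin{equation}\label{class}
[\mu u] = [u] \quad \Longrightarrow \quad \mu \text{ is a root of unity}.
\end{equation}

{\it Step 3.}
We claim that, after replacing $k$ by a multiple, there are nowhere vanishing
sections $\sigma_i$ of $\cO(kM)|_{D_i}$ such that $[\sigma_i(p)]$ is the same for
all the nodes $p \in D_i$.

Let $V_i$ be a source of $C_i$, and let $s_i$ be the residue of $s$ on it.
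This is a rational relative $k$-canonical form on $V_i$ over $D_i$, with values in
$\cO(-kM)$.
It is klt on the generic fiber, for the same reason as in Step 2.
There is a dlt model of $(W, B + g^*D_i)$ which coincides with $W^d$ outside the
inverse image of $D - D_i$.
It is obtained from $W^d$ by a minimal model program over $W$ which contracts the
exceptional divisors of positive log discrepancy (\cite{Bi}~Theorem~1.8).
We apply Lemma~\ref{source} to the strict transform of $V_i$ on this model.
Since $M \cdot D_i = 0$, Propositions~\ref{inequality} and \ref{CM} show that
$\deg \Lambda' = 0$.
Thus Proposition~\ref{isotrivial} applies.

We obtain a finite \'etale covering $T'' \to T'$, which we may take to be Galois
over $D_i$, and a birational map from $V_i \times_{T'} T''$ to a product
$F \times T''$.
It takes $s_i$ to a non-zero element of
\[
H^0(F, \cO(k(K_F + \Delta_F))) \otimes H^0(T'', \cO(-kM))
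\]
for some $\Q$-divisor $\Delta_F$.
As $M$ has degree zero, we have $s_i = \omega_F \otimes \sigma^{-1}$, where
$\sigma$ is a nowhere vanishing section of $\cO(kM)$ on $T''$ and $\omega_F$ is a
klt form on $F$.

Let $p \in D_i$ be a node.
By (S1), $V_i$ contains a source $V_p$ of $C_p$.
We choose $p'' \in T''$ over the image of $V_p$ in $T'$.
Since the covering is \'etale, $V_p$ lifts isomorphically over $p''$, and a local
coordinate $z$ at $p \in D_i$ is also one at $p''$.
Near the fiber over $p''$, the form
\[
s_i\,\sigma\,(dz/z)^k = \omega_F\,(dz/z)^k
\]
has divisor $k(A - \Delta_{V_i})$ on $V_i \times_{T'} T''$.
Since $\omega_F$ is klt, the only divisor over this neighborhood along which the
form has a pole of order $k$ is $F \times p''$.
On the other hand, $V_p$ is an lc center of the dlt pair $(V_i, \Delta_{V_i})$
which is not contained in $\Supp A$.
If it had codimension at least two, there would be several such divisors.
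Hence $V_p$ is a divisor, and it corresponds birationally to $F \times p''$.
Taking the residues, we see that $[\sigma(p'')]$ is the class of $(F, \omega_F)$,
independently of $p$.
The Galois group of $T''$ acts on $\sigma$ by a character.
So a power of $\sigma$ descends to $D_i$, and the claim follows.

{\it Step 4.}
The property in the claim is preserved when $\sigma_i$ is multiplied by a constant.
We choose a maximal tree in the dual graph of $D$, and rescale the $\sigma_i$ so
that they agree at the nodes belonging to the tree.
Then all the classes $[\sigma_i(p)]$ coincide.
By (\ref{class}), at each remaining node $p \in D_i \cap D_j$ the ratio
$\sigma_i(p)/\sigma_j(p)$ is a root of unity.
Hence a common power of the $\sigma_i$ glues to a nowhere vanishing section
on $D$.
\end{proof}

This completes the proof of Theorems~\ref{main} and \ref{main rigid}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

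\section{Compactification of moduli}

Viehweg \cite{Vi95} constructed the quasi-projective moduli scheme of polarized
manifolds with semi-ample canonical bundle.
We take the polarizations up to numerical equivalence (\cite{Vi95}~Theorem~1.14),
and let $P$ be the normalization of an irreducible component.
For canonically polarized manifolds and in Kodaira dimension zero, he found
compactifications to which $\lambda_m$ extends as a nef class \cite{Vi10}.
We obtain a canonical compactification, on which the extension is ample, in every
Kodaira dimension.

\begin{Defn}
A {\it test family} consists of a smooth polarized family over a dense open subset
$Y^0$ of a smooth projective variety $Y$, a lifting $u: Y^0 \to P$ of its moduli
map, and a locally stable family $f: X \to Y$ with $\Delta = 0$.
The generic fiber of $f$ is required to have canonical singularities and to be
birational to that of the smooth family.
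\end{Defn}

A weak semistable reduction gives a test family.
By (F2) and Lemma~\ref{compare}, $\lambda_m(f)$ depends only on $Y$ and the smooth
family.

\begin{Cor}\label{moduli}
Let $m \ge 2$ be an integer such that the manifolds parametrized by $P$ have
non-zero $m$-genus.
Then there is a unique normal projective compactification $\bar P_m$ of $P$
carrying an ample $\Q$-Cartier class $\bar\lambda_m$ with the following property:
for every test family, $u$ extends to a morphism $\bar u: Y \to \bar P_m$ and
$\bar u^*\bar\lambda_m \simq \lambda_m(f)$.
\end{Cor}

\begin{proof}
There is a smooth polarized family over a variety which is proper, surjective and
generically finite over $P$ (cf. \cite{Vi95}~Theorem~9.25).
We apply the weak semistable reduction and (F2), and then take an equivariant
resolution of a Galois closure.
We obtain a test family $f: X \to Y$ such that $f$ is good, $u: Y^0 \to P$ is
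proper, and $\mathbb{C}(Y)/\mathbb{C}(P)$ is a finite Galois extension whose group
$G$ acts on $Y$.
By Theorem~\ref{main}, $\lambda = \lambda_m(f)$ defines a contraction
$\Phi: Y \to \bar Y$.
The translates of $X$ by $G$ become birational to $X$ after a generically finite
base change.
So the class of $\lambda$ in $\Pic(Y) \otimes \Q$ is invariant by
Corollary~\ref{base change}, and $G$ acts on $\bar Y$.
We put $\bar P_m = \bar Y/G$, and let $\bar\lambda_m$ be the class to which
$\lambda$ descends.

Let $X^0 \to Y^0$ be the smooth family and let $y \in Y^0$.
Over a general smooth curve through $y$, the families $X$ and $X^0$ are crepant
birational by Lemma~\ref{compare}, and the pair formed by $X^0$ and its fiber over
$y$ is plt.
Hence $X_y$ is normal and crepant birational to $X^0_y$.
Thus Corollary~\ref{base change}~(2) applies to every base change whose image meets
$Y^0$.

Let $R \subset Y$ be a curve which meets $Y^0$.
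By \cite{Ka85}~Theorem~1.1 and \cite{Vi83}~Theorem~3.5, we have
$\lambda \cdot R = 0$ if and only if the family over $R$ is birationally
isotrivial.
A birational class contains only countably many smooth minimal models, and each
has only countably many numerical polarizations.
So this happens if and only if $u$ is constant on $R \cap Y^0$, and then
$R \subset Y^0$ because $u$ is proper.
Therefore the fibers of $\Phi$ which meet $Y^0$ are the connected components of the
fibers of $u$.
It follows that $\Phi(Y^0)$ is open and is the normalization of $P$ in
$\mathbb{C}(Y)$.
Hence $P$ is open in $\bar P_m$.

Let $f_1: X_1 \to Y_1$ be any test family, with moduli map $u_1$.
There are a generically finite morphism $\nu: Y_2 \to Y_1$ from a smooth projective
variety and a morphism $Y_2 \to Y$, compatible with the maps to $P$, such that the
two induced families are birational.
The pull-back of $\bar\lambda_m$ to $Y_2$ is then $\nu^*\lambda_m(f_1)$.
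So $Y_2 \to \bar P_m$ contracts every curve contracted by $\nu$, and the closure of
the graph of $u_1$ is finite over $Y_1$.
Thus $u_1$ extends, with the required pull-back.

If $\bar P'$ is another such compactification, then $Y \to \bar P'$ is
$G$-invariant and contracts the same curves as $\Phi$.
It induces a finite birational morphism $\bar P_m \to \bar P'$, which is an
isomorphism.
\end{proof}

For Calabi--Yau manifolds, $\bar P_m$ is the Hodge theoretic compactification of
\cite{BFMT}.
For canonically polarized manifolds and large divisible $m$, it is the
normalization of the closure in the moduli space of stable varieties.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The case $m = 1$}

One cannot omit the determinant in Theorem~\ref{main}.
Indeed, if $f_*\omega_{X/Y}^{\otimes m}$ were a semi-ample vector bundle for a
family of stable curves and some $m \ge 2$, then $\omega_{X/Y}$ would be
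semi-ample, and Keel \cite{Ke} showed that this is false in general.

We show that one cannot allow $m = 1$ either.
In relative dimension at most two, $\lambda_1$ is semi-ample by
\cite{BFMT}~Corollary~1.3.
Abstract variations whose Hodge bundles are not semi-ample are given in
\cite{BFMT}~Examples~4.6 and 4.7.
We realize the same phenomenon geometrically, using the cyclic coverings studied by
Albano and Pirola \cite{AP}.

\begin{Prop}
There is a weakly semistable algebraic fiber space $f: X \to Y$, whose general
fiber is birational to a smooth threefold with semi-ample canonical bundle, such
that $f_*\omega_{X/Y}$ is an invertible sheaf which is not semi-ample.
\end{Prop}

\begin{proof}
Let $C_0$ be a curve of genus two, $\eta$ a line bundle of order $5$ on it, and
$C \to C_0$ the associated \'etale cyclic covering.
For $j = 1, \dots, 4$, the space $H^0(K_{C_0} + j\eta)$ has a single generator
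$\alpha_j$.
It is the Hodge line of a two-dimensional eigenspace
$\mathbb{V}_j \subset H^1(C, \mathbb{C})$.
Let $S$ be the K3 surface $w^2 = x_0^5x_1 + x_1^6 + x_2^6$.
The group $\mu_5$ acts on the coordinate $x_0$, and acts faithfully on $H^0(K_S)$.
For a suitable identification of $\mu_5$ with the covering group, the quotient
$(C \times S)/\mu_5$ is a smooth threefold with semi-ample canonical bundle, whose
space of canonical forms is $\alpha_1 \otimes H^0(K_S)$.

We let $(C_0, \eta)$ vary with three moduli, and take a weak semistable reduction
$f: X \to Y$ with $\dim Y = 3$.
The local monodromies are unipotent (\cite{Ka01}), and $\lambda = f_*\omega_{X/Y}$
is the canonical extension of the Hodge line of $\mathbb{V}_1$ (\cite{Ka81}).
Let $\wp_j$ be the multivalued period map of $\mathbb{V}_j$.
It takes values in a disk, and its differential is the quadratic differential
$\alpha_j\alpha_{5-j} \in H^0(2K_{C_0})$.

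We claim that $\alpha_1\alpha_4$ and $\alpha_2\alpha_3$ are linearly independent.
Let $\iota$ be the hyperelliptic involution and write $\dv \alpha_1 = x + y$.
We have $\dv \alpha_{5-j} = \iota(\dv \alpha_j)$.
If the claim were false, then $\dv \alpha_2$ would be one of $x + y$,
$\iota x + \iota y$, $x + \iota y$ and $\iota x + y$.
The first two are impossible since $2\eta \ne \pm\eta$.
By symmetry we may assume that $\dv \alpha_2 = x + \iota y$.
Then $2x \sim K_{C_0} + 3\eta$, so that $2x = \dv \alpha_3 = \iota x + y$.
This gives $x = y = \iota x$ and $\eta = 0$, a contradiction.

Suppose that $\lambda$ is semi-ample.
Its Chern form is a positive multiple of the pull-back of the Poincar\'e form by
$\wp_1$, and so has square zero.
This form computes the intersection numbers of $\lambda$ (\cite{Ko87}~\S5).
Hence a general fiber $Y_1$ of the contraction defined by $\lambda$ has dimension
at least two, and $\wp_1$ is locally constant on it.
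On a dense open subset of $Y_1$, the Hodge line of $\mathbb{V}_1$ and its orthogonal
complement are then local subsystems of rank one.
They have finite monodromy by \cite{De}~4.2.8.
The local system $\mathbb{V}_2$ is Galois conjugate to $\mathbb{V}_1$, so it also
has finite monodromy there.
By the theorem of the fixed part, $\wp_2$ is locally constant on $Y_1$ as well.
This is impossible, because $d\wp_1$ and $d\wp_2$ are independent at a general
point of the threefold $Y$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
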